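\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathsf Y}
\newcommand{\B}{\mathsf B}
\newcommand{\Dil}{\mathsf S}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\Har}{\mathrm H}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[2]{\par\medskip\noindent{\bf \# Step #1:} \underline{#2}.\par\smallskip}

\title[Regularity for nonlinear kinetic Fokker--Planck equations]{Nonlinear kinetic Fokker--Planck equations:\\ H\"older continuity and Harnack inequalities}
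\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop the local regularity theory of kinetic equations with a porous medium or fast diffusion term $\Delta_vf^m$. Bounded entropy solutions are H\"older continuous for every $m>0$, even with measurable coefficients. For constant coefficients, the intrinsic Harnack inequality holds if and only if $|m-1|<1/d$. It survives in this range for measurable coefficients with ellipticity ratio close to one. In contrast with both the linear kinetic theory and the nonlinear parabolic theory, it fails for every $m\neq1$ when this ratio is large.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{A nonlinear kinetic Fokker--Planck equation}

In the equation
\begin{equation}\label{eq:VFP}
\pa_tf+v\cdot\na_xf=\Delta_vf^m+\na_v\cdot(vf),\qquad x,v\in\R^d,
\end{equation}
the diffusion degenerates in two ways. It does not act on the position, and its strength $mf^{m-1}$ vanishes ($m>1$) or blows up ($m<1$) at the vacuum. Bouin, Dolbeault and Mellet \cite{BDM} constructed weak solutions of \eqref{eq:VFP} and derived their diffusion limit. This paper is about the pointwise behaviour of such solutions. A change of variables removes the friction (Section \ref{sec:cor}), so we study
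\begin{equation}\label{eq:K}
\Y f=\na_v\cdot(A\na_vf^m),\qquad \Y:=\pa_t+v\cdot\na_x,\qquad I\le A\le\Lambda I.
\end{equation}
Here $A(t,x,v)$ is a measurable symmetric matrix, $f\ge0$, and $m\in(0,1)\cup(1,\infty)$. The lower bound on $A$ is a normalisation, obtained by multiplying $f$ by a constant.

Each of the two degeneracies is well understood on its own. For $m=1$, local boundedness is due to Pascucci and Polidoro \cite{PP}, H\"older continuity to Wang and Zhang \cite{WZ}, and the Harnack inequality to Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. Weak Harnack inequalities were proved in \cite{GI,GM}. All of these results hold for arbitrary $\Lambda$.

When $f$ does not depend on $x$, H\"older continuity goes back to Caffarelli and Friedman \cite{CF} and to DiBenedetto and Friedman \cite{DBF}. DiBenedetto \cite{DB} found that the Harnack inequality must be stated on cylinders whose shape depends on the size of the solution. DiBenedetto, Gianazza and Vespri \cite{DGV,DGVbook} proved this \emph{intrinsic} inequality for measurable coefficients, for every $m>(d-2)_+/d$ and every $\Lambda$.

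Much less is known when both degeneracies are present. Brigati, Carlier and Dolbeault \cite{BCD} discovered an explicit fundamental solution for $A=I$ and $|m-1|<1/d$, and pointed out in \cite[Section 2.4]{BCD} that a regularity theory was missing. Hao, Wu and Zhang \cite{HWZ} obtained Besov estimates for $m<1$. Carrillo, Koo and Song \cite{CKS} studied relaxation to equilibrium under conditional bounds. For operators that are nonlinear in $\na_vf$, Garain and Nystr\"om \cite{GN} treated linear growth, and Dietert, Niebel and Zacher \cite{DNZ} proved local boundedness under $p$-growth.

To our knowledge, neither continuity nor a Harnack inequality was known for \eqref{eq:VFP} or \eqref{eq:K} with $m\neq1$. We prove the former, and we show that the latter has a range of validity which neither of the two parent theories predicts.

\subsection{Scalings and explicit solutions}

We write $z=(t,x,v)$ and $z_0\circ z=(t_0+t,x_0+x+tv_0,v_0+v)$. Given a level $k>0$ and a velocity radius $r>0$, set
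\[
\tau=k^{1-m}r^2,\qquad \Dil_{k,r}z=(\tau t,\tau rx,rv).
\]
If $f$ solves \eqref{eq:K}, then so does $z\mapsto k^{-1}f(z_0\circ\Dil_{k,r}z)$, with another matrix obeying the same bounds. We use the cylinders
\[
Q_{k,r}(z_0)=z_0\circ\Dil_{k,r}\big((-1,0]\times B_1\times B_1\big),\qquad \Cyl_R=(-R,R)\times B_R\times B_R.
\]
We omit $z_0$ when it is $0$, and we write $Q_r=Q_{1,r}$. The exponent
\[
\mu:=d(m-1)
\]
governs the results. A function of size $k$ on a time slice of $Q_{k,r}$ has mass of order $k^{1-\mu}r^{4d}=k^{1+\mu}\tau^{2d}$. When $k$ decreases at fixed mass, $r$ and $\tau$ both increase if and only if $|\mu|<1$.

It was observed in \cite{BCD} that the equation with $A=I$ preserves quadratic pressures. We need this in the following form. Let
\[
\Phi(s)=\Big(1-\frac{m-1}{2m}\,s\Big)_+^{\frac1{m-1}},\qquad
E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\mathsf K(t)=\begin{pmatrix}t^2&t\\t&1\end{pmatrix},
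\]
where $2\times2$ matrices act on the pair $X=(x,v)$.

\begin{proposition}\label{prop:ell}
Let $D(t)>0$ and let $\Sigma(t)$ be a positive definite $2\times2$ matrix such that
\begin{equation}\label{eq:ODE}
\Sigma'=E\Sigma+\Sigma E^\top+2D\,\mathsf K(0),\qquad D\,(\det\Sigma)^{\mu/2}\ \text{ is constant}.
\end{equation}
Then $f=D^{\frac1{m-1}}\Phi(s)$, with $s=\Sigma^{-1}X\cdot X$, solves \eqref{eq:K} with $A=I$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{prop:ell}}]
Since $(\Phi^m)'=-\Phi/2$, we have $\na_vf^m=-Df\,(\Sigma^{-1}X)_v$. The equation is thus the continuity equation for the linear field $MX$, with $M=E+D\,\mathsf K(0)\Sigma^{-1}$. The first condition in \eqref{eq:ODE} reads $\Sigma'=M\Sigma+\Sigma M^\top$, so $s$ is constant along the flow. The second says that the amplitude is inversely proportional to the Jacobian.
\end{proof}

The first equation in \eqref{eq:ODE} is solved by $\Sigma(t)=2\int^tD(t')\mathsf K(t-t')\dd t'$. When $|\mu|<1$, taking $D=t^{2b-1}$ and integrating from $0$ gives the fundamental solution of \cite{BCD}:
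\begin{equation}\label{eq:B}
\B=t^{-\kappa}\Phi(s),\qquad b=\frac{1-\mu}{2(1+\mu)}>0,\qquad \kappa=d(1+2b).
\end{equation}
It has finite mass, and $\B(z)=T^\kappa\B(Tt,T^{1+b}x,T^bv)$ for all $T>0$.

\subsection{H\"older continuity of weak solutions}

A \emph{weak solution} of \eqref{eq:K} in an open set $\mathcal O$ is a function $0\le f\in L^\infty_\loc(\mathcal O)$ such that $u=f^m$ satisfies $\na_vu\in L^2_\loc(\mathcal O)$ and
\begin{equation}\label{eq:ent}
\Y H(f)+h'(u)\,A\na_vu\cdot\na_vu\le\na_v\cdot\big(h(u)A\na_vu\big)\quad\text{in }\mathcal D'(\mathcal O)
\end{equation}
for all nondecreasing $h\in C^1([0,\infty))$, where $H'(\sigma)=h(\sigma^m)$. The choices $h=\pm1$ give \eqref{eq:K}. The other choices are the usual entropy inequalities for degenerate diffusions \cite{Ca}. They follow from \eqref{eq:K} whenever $\na_vf\in L^2_\loc$, hence always when $m<1$, and also whenever $f$ is continuous (Lemma \ref{lem:auto}). They hold for the solutions constructed in \cite{BDM}.

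\begin{theorem}[H\"older continuity]\label{thm:holder}
Every weak solution of \eqref{eq:K} has a locally H\"older continuous representative. There are $\alpha\in(0,1)$ and $C>0$, depending only on $d$, $m$ and $\Lambda$, such that if $f\le k$ in $Q_{k,r}(z_0)\Subset\mathcal O$, then
\[
\osc_{Q_{k,\rho r}(z_0)}f\le C\,k\,\rho^\alpha\qquad\text{for all }\rho\in(0,1].
\]
\end{theorem}

We always work with this representative.

\subsection{Harnack inequalities}

We say that $\Har(m,\Lambda)$ holds if there are $R>1$ and $c\in(0,1)$ with the following property. Let $f$ be a weak solution of \eqref{eq:K} in $\mathcal O$, for any admissible $A$. Let $k=f(z_0)>0$ and $r>0$ be such that $z_0\circ\Dil_{k,r}\Cyl_R\subset\mathcal O$. Then, with $\tau=k^{1-m}r^2$,
\begin{equation}\label{eq:H}
f(t_0+\tau,\,x_0+\tau v_0+x,\,v_0+v)\ge c\,f(z_0)\qquad\text{for all }|x|\le c\,\tau r,\ |v|\le c\,r.
\end{equation}
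This is the kinetic form of DiBenedetto's inequality. Since $r$ is free, a constant in front of the waiting time $\tau$ can be absorbed in $R$ and $c$.

\subsubsection{Range of validity}

\begin{theorem}[Harnack inequality]\label{thm:harnack}
Property $\Har(m,\Lambda)$ holds in each of the following cases:
\begin{enumerate}[\rm(i)]
\item $|m-1|<1/d$ and $\Lambda\le\Lambda_0$, for some $\Lambda_0=\Lambda_0(d,m)>1$;
\item $\Lambda$ is arbitrary and $|m-1|\le\eps_0$, for some $\eps_0=\eps_0(d,\Lambda)>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality of the exponents]\label{thm:sharp}
If $|m-1|\ge1/d$, then $\Har(m,1)$ fails.
\end{theorem}

For $A=I$, the Harnack inequality therefore holds exactly in the range where the fundamental solution \eqref{eq:B} exists. The upper critical exponent $1+1/d$ has no parabolic counterpart.

\subsubsection{Measurable coefficients}

Some restriction on $\Lambda$ is necessary for every $m\ne1$. The mechanism depends on the sign of $m-1$.

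\begin{theorem}[Permanent walls when $m>1$]\label{thm:wall}
Let $m>1$. There are $\Lambda_1=\Lambda_1(m)$, a coefficient $A=aI$ with $1\le a\le\Lambda_1$, and a bounded weak solution $f\not\equiv0$ in $(1,\infty)\times\R^{2d}$ which vanishes on $\{v_1\le0\}$ at all times. Moreover, $\Har(m,\Lambda_1)$ fails.
\end{theorem}

\begin{theorem}[Loss of positivity when $m<1$]\label{thm:hole}
Let $m<1$. There are $\Lambda_1=\Lambda_1(m)$, a coefficient $A=aI$ with $1\le a\le\Lambda_1$, and a bounded weak solution in $(-1,\infty)\times\R^{2d}$ which is positive at one point of a free transport line and vanishes at a later point of that line. Moreover, $\Har(m,\Lambda_1)$ fails.
\end{theorem}

In both examples the diffusivity is much larger on one side of each velocity profile than on the other. This pushes mass in a fixed direction, while the shear due to $v\cdot\na_x$ keeps the profiles from flattening.

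For $|m-1|<1/d$, let $\Lambda_*(d,m)$ be the supremum of those $\Lambda$ for which $\Har(m,\Lambda)$ holds. The theorems above give
\[
1<\Lambda_*(d,m)<\infty,\qquad \lim_{m\to1}\Lambda_*(d,m)=\infty.
\]
Our examples also give $\Lambda_*=O((m-1)^{-2})$ as $m\to1$. We do not determine the value of $\Lambda_*$.

\subsubsection{The equation with friction}

\begin{corollary}\label{cor:VFP}
The solutions of \eqref{eq:VFP} constructed in \cite[Theorems 1.2 and 1.3]{BDM} are locally H\"older continuous for $t>0$. If $1-1/d<m<1$ and the initial datum is not zero, they are positive everywhere for $t>0$.
\end{corollary}

\section{H\"older continuity}

The proof follows the two alternatives of the intrinsic scaling method \cite{DBF,DGVbook}. Its outline is as follows.
\begin{enumerate}
\item If $f$ is not small on most of a cylinder, then it is bounded from below on a smaller one. The equation is uniformly elliptic in $v$ there.
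\item Otherwise, the linear theory applied to an upper truncation of $f$ lowers the supremum.
\end{enumerate}
The first step is the one which sees the vacuum. It uses a truncation from both sides, whose equation contains a measure, together with an estimate for Kolmogorov's equation with $L^1$ data.

From now on $\na$ and $\Delta$ act on $v$. A solution in a cylinder means a solution in a neighbourhood of its closure.

\subsection{Entropy and energy inequalities}

Suppose that $\Y w=\na\cdot G+S$ with $w,\na w,G\in L^2_\loc$ and $S\in L^1_\loc$. For $\beta\in C^2$ with $\beta'$ and $\beta''$ bounded,
\begin{equation}\label{eq:chain}
\Y\beta(w)=\na\cdot(\beta'(w)G)-\beta''(w)\,G\cdot\na w+\beta'(w)S.
\end{equation}
To see this, mollify in $(t,x)$ only, which commutes with $\Y$ and $\na$, and pass to the limit. The same argument applies to inequalities if $\beta'\ge0$.

\begin{lemma}\label{lem:auto}
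Let $0\le f\in L^\infty_\loc$ solve \eqref{eq:K} in distributions, with $\na f^m\in L^2_\loc$. If $\na f\in L^2_\loc$, or if $f$ is continuous, then $f$ is a weak solution.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:auto}}]
Since $\na u=0$ a.e.\ on $\{u=0\}$, dominated convergence reduces \eqref{eq:ent} to the case where $h$ is constant near $0$. Then $H\in C^2$, and \eqref{eq:chain} gives \eqref{eq:ent} with equality wherever $\na f\in L^2_\loc$. If $f$ is continuous, this covers the open set $\{f>0\}$. Near a zero of $f$, $H(f)$ is an affine function of $f$ and \eqref{eq:ent} is the equation itself.
\end{proof}

Let $f$ be a weak solution, $k\in(0,1]$ and $U_k=(k^m-f^m)_+$. By approximation, \eqref{eq:ent} holds for nondecreasing $h$ which are Lipschitz and piecewise $C^1$. Letting $h$ tend to a step function, we find
\begin{equation}\label{eq:kato}
\Y(f-k)_+\le\na\cdot\big(A\na(f^m-k^m)_+\big),\qquad
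\mathfrak m_k:=\na\cdot(A\na U_k)-\Y(k-f)_+\ge0.
\end{equation}
In particular $\mathfrak m_k$ is a measure. Next take $h(u)=-(k^m-u)_+$ and $H(f)=\int_f^\infty(k^m-\sigma^m)_+\dd\sigma$. Then $0\le H(f)\le\mathbf 1_{\{f<k\}}$. For a cut-off function $\chi\ge0$, we test \eqref{eq:ent} with $\chi^2$ and the definition of $\mathfrak m_k$ with $\chi$. This gives
\begin{equation}\label{eq:energy}
\int\chi^2|\na U_k|^2\le C\int_{\{f<k\}}\big(|\chi\Y\chi|+|\na\chi|^2\big),\qquad
\int\chi\dd\mathfrak m_k\le C\int_{\{f<k\}}\big(|\Y\chi|+|\na U_k||\na\chi|\big).
\end{equation}
Both inequalities remain true when all integrals are restricted to $\{t<0\}$, because a nonincreasing cut-off in time produces a term with a favourable sign.

\subsection{A lower bound from a measure estimate}

\begin{proposition}\label{prop:DG}
There is $\nu=\nu(d,m,\Lambda)>0$, locally uniform in $m\in(0,\infty)$ and $\Lambda$, such that every weak solution in $Q_{k,r}(z_0)$ satisfies
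\[
|\{f<k/2\}\cap Q_{k,r}(z_0)|\le\nu\,|Q_{k,r}|\quad\Longrightarrow\quad f\ge k/4\ \text{ a.e.\ in }Q_{k,r/2}(z_0).
\]
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{prop:DG}}]
By scaling we take $k=r=1$ and $z_0=0$. Set
\[
k_n=\tfrac14+2^{-n-2},\qquad \rho_n=\tfrac12+2^{-n-1},\qquad y_n=|\{f<k_n\}\cap Q_{\rho_n}|,
\]
and $Q'=Q_{(\rho_n+\rho_{n+1})/2}$. Choose $0\le\chi\le1$, equal to $1$ on $Q_{\rho_{n+1}}$ and vanishing on $\{t\le0\}\setminus Q'$, with $|\Y\chi|+|\na\chi|\le C2^n$.

The first inequality in \eqref{eq:energy} gives $\int_{Q'}|\na U_{k_n}|^2\le C4^ny_n$. The gradient vanishes a.e.\ outside $\{f<k_n\}$, and $|\na U_{k_{n+1}}|\le|\na U_{k_n}|$. By the Cauchy--Schwarz inequality and the second inequality in \eqref{eq:energy},
\begin{equation}\label{eq:L1}
\int_{Q'}|\na U_{k_n}|\le C2^ny_n,\qquad \int_{\{t<0\}}\chi\dd\mathfrak m_{k_{n+1}}\le C4^ny_n.
\end{equation}

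Let $w=(k_n-f)_+-(k_{n+1}-f)_+$. This function depends on $f$ only through its values in $[\frac14,\frac12]$, so $|\na w|\le C|\na U_{k_n}|$. With $G=A\na(U_{k_n}-U_{k_{n+1}})$, \eqref{eq:kato} gives $\Y w\le\na\cdot G+\mathfrak m_{k_{n+1}}$. Hence
\[
(\Y-\Delta)(\chi w)\le\na\cdot\big(\chi G-\na(\chi w)\big)+\chi\,\mathfrak m_{k_{n+1}}+w\,\Y\chi-G\cdot\na\chi.
\]
By \eqref{eq:L1} and Lemma \ref{lem:kolm}, $\|\chi w\|_{L^q(\{t<0\})}\le C4^ny_n$ for some $q=q(d)>1$. Since $w=2^{-n-3}$ on $\{f<k_{n+1}\}$, we obtain
\[
y_{n+1}\le C\,8^{qn}\,y_n^{\,q}.
\]
Therefore $y_n\to0$ if $y_0$ is small enough.
\end{proof}

\subsection{Decay of the oscillation}

\begin{lemma}\label{lem:alt}
There are $\sigma,\gamma\in(0,1)$, depending only on $d,m,\Lambda$, such that a weak solution with $f\le1$ in $Q_1$ satisfies either $f\ge1/4$ a.e.\ in $Q_\sigma$, or $f\le\gamma$ a.e.\ in $Q_\sigma$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:alt}}]
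By scaling, we may assume instead that $f\le1$ in $Q_R$, with $R=R(d,m,\Lambda)$ as large as we like. If $|\{f<1/2\}\cap Q_1|\le\nu|Q_1|$, Proposition \ref{prop:DG} gives the first alternative.

Otherwise $\{f<1/2\}$ has measure at least $\nu|Q_1|/2$ in $K^-=\overline{Q_1}\cap\{t\le-\nu/2\}$. By \eqref{eq:kato}, $g=1-(2f-1)_+$ is a nonnegative supersolution of the linear equation \eqref{eq:lin} with matrix $m\max\{f,1/2\}^{m-1}A$. The ellipticity constants of this matrix depend only on $m$ and $\Lambda$. Moreover $g=1$ on $\{f<1/2\}$. Lemma \ref{lem:chain}, applied with $K^+=\overline{Q_{\sqrt\nu/2}}$, gives $g\ge\eta$ on $K^+$, that is, $f\le1-\eta/2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:holder}}]
Take $k=r=1$ and $z_0=0$. Choose $\varrho,\lambda\in(0,1)$ such that $Q_\lambda\subset Q_{\gamma,\varrho}\subset Q_\sigma$. The maps $\Dil_{k,r}$ are diagonal and commute, so
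\begin{equation}\label{eq:incl}
Q_{\lambda^j}\subset Q_{\gamma^n,\lambda^{j-n}\varrho^n}\qquad\text{for }j\ge n\ge0.
\end{equation}
Suppose that $f\le\gamma^n$ in $Q_{\gamma^n,\varrho^n}$, as is the case for $n=0$. By Lemma \ref{lem:alt} and scaling, either the same statement holds for $n+1$, or $\gamma^n/4\le f\le\gamma^n$ in $Q_{\gamma^n,\sigma\varrho^n}$. In the second case we stop. The rescaled function then solves a linear equation with controlled ellipticity, and Proposition \ref{prop:lin}(b) gives
\[
\osc_{Q_{\gamma^n,\rho\varrho^n}}f\le C\gamma^n\rho^{\alpha_0}\qquad\text{for }\rho\le1.
\]
Whether or not the process stops, \eqref{eq:incl} shows that the essential oscillation of $f$ on $Q_{\lambda^j}$ is at most $C\max\{\gamma,\lambda^{\alpha_0}\}^j$. This is the stated estimate. It applies at every point of $\mathcal O$, with locally uniform $k$ and $r$, and so it provides a locally H\"older continuous representative.
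\end{proof}

\section{Harnack inequality: expansion of positivity}

Theorem \ref{thm:harnack} rests on the following statement. A lower bound on an intrinsic cylinder yields a lower bound on a later one, which is larger \emph{both} in velocity and in time.

\begin{proposition}\label{prop:exp}
In each case of Theorem \ref{thm:harnack}, there are $T,R>0$, $\gamma\in(0,1)$ and $\varrho\ge2$, with $\vartheta:=\gamma^{1-m}\varrho^2\ge2$, such that every weak solution in $\Cyl_R$ with $f\ge1$ in $Q_1$ satisfies
\[
f\ge\gamma\quad\text{in }Q_{\gamma,\varrho}\big((t,0,0)\big)\quad\text{for all }t\in[T,2T].
\]
\end{proposition}

In both cases we first prove a lower bound outside a small set, and then remove that set with Proposition \ref{prop:DG}.

\subsection{The case \texorpdfstring{$|m-1|<1/d$}{|m-1|<1/d} with \texorpdfstring{$\Lambda$}{Lambda} close to \texorpdfstring{$1$}{1}}

We assume $\Lambda\le2$ and choose the parameters $\eta,L,T,\theta,R,\delta$ in this order. The small number $\eta=\eta(d,m)$ is fixed in Step 2. Choose $L$ so that $\B(1,\cdot)$ has mass at most $\eta$ outside $B_{L^3}\times B_L$. After a scaling and a time translation, we may assume that $f\ge1$ in $Q_L((1,0,0))$. We must then bound $f$ from below in $Q_{\gamma,\varrho L}((1+t,0,0))$.

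\step{1}{Comparison in $L^1$ with the fundamental solution}

We claim that for every $T\ge4$ there are $R$ and $\Lambda_0>1$ such that, if $\Lambda\le\Lambda_0$,
\begin{equation}\label{eq:stab}
\int_{\{\Phi(s)\ge1/2\}}(\B-f)_+(t)\dd x\dd v\le3\eta\qquad\text{for all }t\in[1,3T].
\end{equation}
In this step $t\in[1,3T]$, so that $\B\le1$, and constants may depend on $T$.

Let $\zeta$ be smooth, with $0\le\zeta\le1$, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $\theta\le1/4$, set $\phi=\zeta(\Phi(s)/\theta)^2$. This is a fixed smooth function of $\pi/\theta^{m-1}$, where $\pi=1-\frac{m-1}{2m}s$. We have $|\Y\pi|+|\na\pi|^2\le Cs$ and $|\Delta\pi|\le C$. On the set where $\phi$ varies, $\pi$ is comparable to $\theta^{m-1}$, $\B\le C\theta$ and $\B^m\le C\theta\pi$.
\begin{itemize}
\item If $m>1$, this set has measure at most $C\theta^{m-1}$, and on it $|\Y\phi|\le C/\pi$ and $|\Delta\phi|\le C/\pi^2$.
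\item If $m<1$, it has measure at most $C\theta^{\mu}$, and on it $|\Y\phi|\le C$ and $|\Delta\phi|\le C/\pi$.
\end{itemize}
Since $\mu>-1$, we can fix $\theta$ so that
\begin{equation}\label{eq:cut}
\int_1^{3T}\!\!\int\big(\B|\Y\phi|+\B^m|\Delta\phi|\big)\le C\big(\theta+\theta^{1+\mu}\big)\le\eta.
\end{equation}
We then fix $R$ so that $\Cyl_{R-1}$ contains the support of $\phi$ for these times. On this support $\B$ is smooth and bounded from below. Constants may now depend on $\theta$ and $R$ too.

Let $\delta>0$ be less than a quarter of the minimum of $\B$ on $\supp\phi$, and assume $\Lambda\le1+\delta$. Let $\beta=\beta_\delta$ be smooth and convex, with
\begin{equation}\label{eq:beta}
\beta=0\ \text{ on }(-\infty,0],\qquad \beta'=1\ \text{ on }[\delta,\infty),\qquad \beta''\le2/\delta.
\end{equation}
Set $w=\B-f$, $U=\B^m-f^m$ and $G=\na\B^m-A\na f^m$. Then $\Y w=\na\cdot G$. The chain rule \eqref{eq:chain} is valid near $\supp\phi$, because $f$ is continuous: near a point where $f>0$ we have $\na w\in L^2$, and near a zero of $f$ we have $w>\delta$, where $\beta$ is affine. Writing $G=\na U+(I-A)\na f^m$ and integrating by parts, we find
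\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\beta(w)\phi={}&\int\big(\beta(w)\Y\phi+\beta'(w)U\Delta\phi\big)+\int\beta'(w)(A-I)\na f^m\cdot\na\phi\\
&+\int\beta''(w)\,(U\na\phi-\phi G)\cdot\na w\ =:\ I_1+I_2+I_3.
\end{align*}
All integrands vanish unless $f<\B\le1$. Thus the time integral of $|I_1|$ is at most $\eta$, by \eqref{eq:cut}. That of $|I_2|$ is at most $C\delta$, by \eqref{eq:energy} with $k=1$.

Where $0<w<\delta$ and $\phi\neq0$, the function $f$ is bounded from below, $|U|\le C\delta$, and
\[
G-mf^{m-1}A\na w=m\big(\B^{m-1}I-f^{m-1}A\big)\na\B=O(\delta).
\]
As $|\na\phi|\le C\sqrt\phi$, the integrand of $I_3$ is at most
\[
\beta''(w)\big(-c\,\phi|\na w|^2+C\delta\sqrt\phi\,|\na w|\big)\le C\delta^2\beta''(w)\le C\delta.
\]
At time $1$ we have $w\le0$ in $B_{L^3}\times B_L$, so $\int\beta(w)\phi\le\eta$. Finally $w_+\le\beta(w)+\delta$. Hence $\int w_+(t)\phi\le2\eta+C\delta$, and \eqref{eq:stab} follows for small $\delta$.

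\step{2}{Pointwise lower bound}

The function $\tilde f(z)=T^\kappa f(Tt,T^{1+b}x,T^bv)$ is a weak solution. This scaling preserves $\B$, $s$ and the mass, so $\tilde f$ satisfies \eqref{eq:stab} for $t\in[1/4,3]$. Choose $\rho=\rho(d,m)$ such that $\Phi(s)\ge1/2$ on $K=[1/4,3]\times B_\rho\times B_\rho$. On $K$ we have $\B\ge k:=3^{-\kappa}/2$, and so
\[
|\{\tilde f<k/2\}\cap K|\le18\eta/k.
\]
There is $r=r(d,m)$ such that $Q_{k,r}(z)\subset K$ for all $z\in[1/2,3]\times B_{\rho/2}\times B_{\rho/2}$. Fix $\eta$ by $18\eta/k=\nu|Q_{k,r}|$. Proposition \ref{prop:DG} gives $\tilde f\ge k/4$ at all these points. Thus, for some $c_0=c_0(d,m)\in(0,1)$,
\[
f\ge c_0T^{-\kappa}\qquad\text{in }[T/2,3T]\times B_{c_0T^{1+b}}\times B_{c_0T^b}.
\]
Put $\gamma=c_0T^{-\kappa}$ and $\varrho=c_1T^b$. Since $\kappa(m-1)+2b=1$, we get $\vartheta=c_0^{1-m}c_1^2T$. If $c_1$ is small in terms of $c_0$ and $L$ only, the set above contains $Q_{\gamma,\varrho L}((1+t,0,0))$ for all $t\in[T,2T]$. Since $b>0$, we can now take $T$ so large that $\varrho\ge2$ and $\vartheta\ge2$. This proves Proposition \ref{prop:exp} in case (i). \qed

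\subsection{The case of \texorpdfstring{$m$}{m} close to \texorpdfstring{$1$}{1}}

Let $\eps=|m-1|\le1/8$. Here constants depend only on $d$ and $\Lambda$. Take $K^-=\overline{Q_1}$ and $K^+=[4,20]\times\overline B_{11}\times\overline B_3$. Choose $R$ so that Lemma \ref{lem:chain}, translated in time, applies to these sets within $\Cyl_{R-2}$.

By \eqref{eq:kato}, $g=\min\{f,1\}$ satisfies $\Y g\ge\na\cdot(A\na g^m)$. We use \eqref{eq:ent} with $h(u)=\min\{u,1\}^{\frac3{2m}-1}-1$, approximated by $h(\max\{u,1/n\})$. The flux on its right-hand side is controlled by \eqref{eq:energy}, and we obtain
\[
\int_{\Cyl_{R-1}}g^{-1/2}|\na g|^2\le C.
\]
Moreover $|mg^{m-1}-1|\le C\eps g^{-1/4}$ for $0<g\le1$. Hence $\mathcal E=\mathbf 1_{\Cyl_{R-1}}A\na(g^m-g)$ satisfies $\|\mathcal E\|_{L^2}\le C\eps$.

Extend $A$ by $I$, and let $\psi$ solve $\Y\psi=\na\cdot(A\na\psi-\mathcal E)$ with $\psi(-R)=0$. By Proposition \ref{prop:lin}(d), $\|\psi\|_{L^2(\Cyl_R)}\le C\eps$. The function $g+\psi$ is a supersolution of the linear equation with matrix $A$ in $\Cyl_{R-1}$. Its negative part is a subsolution bounded by $|\psi|$. By Proposition \ref{prop:lin}(a), $g+\psi+C\eps\ge0$ in $\Cyl_{R-2}$.

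For small $\eps$, this nonnegative supersolution exceeds $1/2$ on half of $Q_1$. By Lemma \ref{lem:chain}, it is at least $\eta=\eta(d,\Lambda)\in(0,1)$ on $K^+$. Chebyshev's inequality for $\psi$ then gives $|\{f<\eta/2\}\cap K^+|\le C\eps^2$.

For small $\eps$, Proposition \ref{prop:DG} with $k=\eta$ and $r=1/4$ yields $f\ge\eta/4$ in $[5,20]\times B_{10}\times B_2$. We take $\gamma=\eta/4$, $\varrho=2$ and $T=10$. Then $\vartheta\in[2,5]$ for small $\eps$, and Proposition \ref{prop:exp} follows in case (ii). \qed

\subsection{Proof of Theorem \ref{thm:harnack}}

We adapt the point selection argument of Krylov and Safonov \cite{KS}, as used in \cite{DB,DGV}, to the dilations given by Proposition \ref{prop:exp}. Let $f$ be a weak solution in $\Cyl_{R'}$ with $f(0)=1$. The radius $R'=R'(d,m,\Lambda)$ is chosen to contain all the cylinders used below.

\step{1}{Selection of a point}

Start from $z_0=0$. Suppose that $f(z_n)\ge\gamma^{-n}$. If $f\ge\gamma^{-n-1}$ at some point of $Q_{\gamma^{-n},\varrho^{-n}}(z_n)$, call this point $z_{n+1}$. Otherwise stop. Since $\varrho,\vartheta\ge2$, all these points satisfy
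\[
-2\le t_n\le0,\qquad |v_n|\le2,\qquad |x_n|\le6.
\]
As $f$ is locally bounded, the process stops at some $N$. The solution $\gamma^Nf(z_N\circ\Dil_{\gamma^{-N},\varrho^{-N}}z)$ is at least $1$ at the origin and at most $1/\gamma$ in $Q_1$. By Theorem \ref{thm:holder}, it is at least $1/2$ in $Q_{1/2,r_0}$, with $r_0$ independent of $f$ and $N$. We may assume $\tau_0:=2^{m-1}r_0^2\le1$. For $n\in\mathbb Z$, set
\[
k_n=\gamma^n/2,\qquad r_n=\varrho^nr_0,\qquad \tau_n=k_n^{1-m}r_n^2=\vartheta^n\tau_0.
\]
We have shown that the statement
\begin{equation}\label{eq:ind}
f\ge k_n\quad\text{in }Q_{k_n,r_n}\big(z_N\circ(s_n,0,0)\big)
\end{equation}
holds for $n=-N$, with $s_{-N}=0$.

\step{2}{Iteration}

By Proposition \ref{prop:exp} and scaling, \eqref{eq:ind} passes from $n$ to $n+1$ for any choice of $s_{n+1}-s_n$ in $[T\tau_n,2T\tau_n]$. Fix $J\ge1$, independent of $f$ and $N$, such that
\[
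T\tau_{J-1}\ge T+2,\qquad r_J>3,\qquad \tau_Jr_J>11+2T\tau_J.
\]
Let $T_*=T\sum_{n<J}\tau_n\le T\tau_J$. Then
\[
0\le T_*-t_N-T\sum_{n=-N}^{J-1}\tau_n\le T+2.
\]
We take the shortest allowed step for $n<J-1$, and we adjust the last step so that $t_N+s_J=T_*$. The top of the last cylinder is centred at $(x_N+s_Jv_N,v_N)$, where $|x_N+s_Jv_N|\le10+2T\tau_J$. Hence
\[
f\ge k_J\qquad\text{on }\{T_*\}\times B_1\times B_1.
\]
The numbers $k_J$ and $T_*$ do not depend on $f$, and \eqref{eq:H} follows by scaling. \qed

\subsection{Proof of Corollary \ref{cor:VFP}}\label{sec:cor}

We regard solutions on the torus as periodic functions. Define $g$ by $f(t,x,v)=e^{dt}g(1-e^{-t},x,e^tv)$. Then $g$ solves
\[
\Y g=(1-t)^{-3-\mu}\Delta g^m,\qquad 0<t<1,
\]
which is of the form \eqref{eq:K} locally in time.

The solutions of \cite{BDM} are bounded on finite time intervals and satisfy $\na f^{q/2}\in L^2$ for all $q>m$. For $m<2$, Lemma \ref{lem:auto} therefore applies. For $m\ge2$, they are a.e.\ limits of uniformly bounded solutions of the equation with an added viscosity $\eps\Delta f$, and the approximations have $\na f\in L^2$ and $\na f^m$ bounded in $L^2$ \cite[Section 2]{BDM}. For $h$ constant near $0$, \eqref{eq:chain} gives \eqref{eq:ent} for the approximations, up to a term $\eps\Delta H(g)$ multiplied by a function of time. This term tends to zero in distributions, and the dissipation is weakly lower semicontinuous. So \eqref{eq:ent} holds in the limit, and Theorem \ref{thm:holder} applies.

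Now let $1-1/d<m<1$. On short time intervals the ellipticity ratio is below $\Lambda_0$. Since $g$ is defined for all $(x,v)$, \eqref{eq:H} applies to a constant multiple of $g$ at every point of time $t$ where $g>0$. It does so for every waiting time $\tau\le\bar\tau$, where $\bar\tau>0$ is locally uniform in $t\in(0,1)$.

Suppose that $g(t)\not\equiv0$. If $g(t)$ has no zero, then \eqref{eq:H} shows that $g(t+\tau)$ has none. Otherwise $g(t)$ takes positive values $k_n\to0$ along a bounded sequence of points. The corresponding radii $r_n=(\tau k_n^{m-1})^{1/2}$ tend to infinity, and \eqref{eq:H} again gives $g(t+\tau)>0$ everywhere. By weak continuity at the initial time, $g(t)\not\equiv0$ for small $t$. The result follows. \qed

\section{Counterexamples: constant coefficients}

This section proves Theorem \ref{thm:sharp}. The solutions of Proposition \ref{prop:ell} are continuous, with $\na f^m$ locally bounded. They are weak solutions by Lemma \ref{lem:auto}.

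\subsection{The case \texorpdfstring{$m\ge1+1/d$}{m >= 1+1/d}}

The following obstruction is used again in Section \ref{sec:rough}.

\begin{lemma}\label{lem:obs}
Let $m>1$ and assume $\Har(m,\Lambda)$. Let $f\not\equiv0$ be a weak solution in the half-space $\{v_1<\ell\}$ of $\R^{1+2d}$ which vanishes for $t\le0$. Then $v_1$ is not bounded from below on $\{f>0\}$, and $tf^{m-1}$ is not bounded from above.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:obs}}]
Suppose that the infimum $\ell'$ of $v_1$ on $\{f>0\}$ is finite. Choose $r$ with $\ell'+(R+1)r<\ell$, and $z_0\in\{f>0\}$ with $v_{0,1}<\ell'+cr$. Then \eqref{eq:H} applies at $z_0$, and $f$ is positive at a point where $v_1<\ell'$. This is absurd.

Given any $r>0$, we can therefore find $z_0$ with $k=f(z_0)>0$ and $v_{0,1}<\ell-Rr$. We have $t_0>0$. At the point $z_0\circ(\tau,0,0)$, \eqref{eq:H} gives $tf^{m-1}\ge\tau(ck)^{m-1}=c^{m-1}r^2$.
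\end{proof}

Let $\mu\ge1$. Solve \eqref{eq:ODE} with $D=(\det\Sigma)^{-\mu/2}$ and $\Sigma(0)=I$. Since $(\det\Sigma)'=2D\Sigma_{xx}>0$, the function $D$ decreases and the solution is global. Moreover $\Sigma(t)\ge2D(t)\int_0^t\mathsf K$, so $\det\Sigma\ge D^2t^4/3$. It follows that $D\le Ct^{-2\mu/(1+\mu)}$. Together with $D\le1$ and $\mu\ge1$, this gives
\[
tf^{m-1}\le tD\le C
\]
for the corresponding solution $f$.

The velocities in the support of $f(t)$ fill the ball of radius $V(t)=\big(\frac{2m}{m-1}\Sigma_{vv}(t)\big)^{1/2}$, and $V$ is strictly increasing. After extension by zero to $t\le0$, $f$ is thus a nonzero continuous solution in $\{v_1<-V(0)\}$. By Lemma \ref{lem:obs}, $\Har(m,1)$ fails.

\subsection{The case \texorpdfstring{$m\le1-1/d$}{m <= 1-1/d}}

Let $n\le d$ be the smallest integer such that $\omega:=n(1-m)\ge1$. Then $\omega<2$. A solution in dimension $n$ is also a solution in dimension $d$, independent of the other variables. We work in dimension $n$, where $\mu=-\omega$, and we take $\Sigma(t)=2\int_{-\infty}^tD(t')\mathsf K(t-t')\dd t'$.

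If $\omega=1$, let $D=e^t$. Then $\Sigma=e^t\Sigma(0)$ and \eqref{eq:ODE} holds. We obtain a solution on the whole space with $f(t,0,0)=e^{-nt}$. This contradicts \eqref{eq:H} at $z_0=0$ for large $r$.

If $\omega>1$, let $D=|t|^{-q}$ for $t<0$, where $q=2\omega/(\omega-1)>4$. Then $\det\Sigma$ is a multiple of $|t|^{4-2q}$ and \eqref{eq:ODE} holds. The solution is positive and tends uniformly to zero as $t\to0^-$. So does
\[
|\na f^m|\le D^{\frac m{m-1}}\,\Phi(s)\sqrt s\,\big((\Sigma^{-1})_{vv}\big)^{1/2},
\]
because $\Phi(s)\sqrt s$ is bounded and $(\Sigma^{-1})_{vv}$ is a multiple of $|t|^{q-1}$. Extended by zero to $t\ge0$, $f$ is a weak solution on the whole space. This contradicts \eqref{eq:H} at $z_0=(-1,0,0)$ for large $r$. \qed

\section{Counterexamples: measurable coefficients}\label{sec:rough}

It suffices to prove Theorems \ref{thm:wall} and \ref{thm:hole} for $d=1$, since the solutions can then be regarded as functions of $(t,x_1,v_1)$. We build a coefficient together with an explicit supersolution, and then we place a true solution below it.

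\subsection{A barrier invariant under both scalings}

Let $\sigma$ be the sign of $m-1$, and let $p=1/|m-1|$. In the region $\{\sigma t>0,\ \sigma x>0\}$, we look for $a=a(\xi)$ and
\[
F=\Big|\frac{x^2}{t^3}\Big|^{\frac1{m-1}}W(\xi),\qquad \xi=\frac{vt}x.
\]
We have $\Y\log|x^2/t^3|=(2\xi-3)/t$ and $\Y\xi=\xi(1-\xi)/t$. Hence $\Y F\ge\pa_v(a\pa_vF^m)$ is equivalent to
\begin{equation}\label{eq:prof}
J'\le p(2\xi-3)W+\sigma\,\xi(1-\xi)W',\qquad J:=a\,(W^m)'.
\end{equation}
For a small $\eps>0$, define a continuous function $W$ on $(\frac12,\infty)$ by
\[
W(\xi)=\begin{cases}
W_1\,(16\xi-8)^{\frac1{m-1}}&\text{if }\frac12<\xi\le\frac9{16},\\[2pt]
\big(1+\eps(4-\xi)_+^2\big)^{1/m}&\text{if }\xi\ge\frac9{16},
\end{cases}
\]
where $W_1\in[1,2]$ is determined by continuity. Set
\[
a=\frac{W_1^{1-m}}{128\,mp}\ \text{ on }\big(\tfrac12,\tfrac9{16}\big),\qquad
a=\frac{p\,\xi}{2\eps}\ \text{ on }\big(\tfrac9{16},4\big).
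\]
For $\xi>4$ the value of $a$ is irrelevant, since $W'=0$ there.

\begin{lemma}\label{lem:prof}
For small $\eps$, inequality \eqref{eq:prof} holds in distributions on $(\frac12,\infty)$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:prof}}]
On $(\frac12,\frac9{16})$ put $y=\xi-\frac12$. Then $J=\sigma W/8$ and $\sigma W'=pW/y$. Thus \eqref{eq:prof} reduces to
\[
\tfrac18\le(2\xi-3)y+\xi(1-\xi)=\tfrac14-2y+y^2,
\]
which is true for $y\le\frac1{16}$.

On $(\frac9{16},4)$ we have $J=-p\xi(4-\xi)$, so $J'=p(2\xi-4)$. The right-hand side of \eqref{eq:prof} is $p(2\xi-3)+O(\eps)$, which is larger for small $\eps$. On $(4,\infty)$ we have $J=0$ and the right-hand side is positive.

The flux $J$ is continuous at $4$. At $\frac9{16}$ it jumps from $\sigma W_1/8$ to a value below $-p$. This is a downward jump: it is clear if $\sigma=1$, and if $\sigma=-1$ then $p>1$ and $W_1\le2$.
\end{proof}

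After multiplying $F$ by a constant, we may assume $1\le a\le\Lambda_1(m)$ on $(\frac12,4)$. We set $a=1$ at all points $(t,x,v)$ where it has not yet been defined. For $m$ near $1$, $\eps$ can be taken independent of $m$, and then $\Lambda_1=O(p^2)$. Let
\[
\mathcal W=\{\sigma t>0,\ \sigma x>0,\ \xi>1/2\}\subset\{v>0\}.
\]
\begin{itemize}
\item If $m>1$, extend $F$ by $0$ outside $\mathcal W$. Both $W$ and $J$ vanish at $\xi=\frac12$, $W'$ is integrable, and $F=O(x^{2p})$ as $x\to0$, locally uniformly in $t>0$. Hence $F$ is a continuous supersolution in $\{t>0\}$. It belongs to $W^{1,1}_\loc$, and $\pa_vF^m$ is locally bounded.
\item If $m<1$, then $W\ge1$, and $F$ tends to $+\infty$ at every boundary point of $\mathcal W$ with $t<0$. We replace $F$ by $\min\{F,1\}$ and extend it by $1$ outside $\mathcal W$. By \eqref{eq:chain}, this is a positive, locally Lipschitz supersolution in $\{t<0\}$.
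\end{itemize}
In both cases $\pa_vF=0$ wherever $|v|>4|x|/|t|$.

\subsection{Existence of a solution below the barrier}

\begin{lemma}\label{lem:cauchy}
Let $d=1$, let $1\le a\le\Lambda$ be measurable on $\R^3$, let $t_0\in\R$, and let $0\le f_0\in C_c(\R^2)$. There is a bounded weak solution $f$ in $(t_0,\infty)\times\R^2$ with the following properties.
\begin{enumerate}[\rm(a)]
\item If $f_0$ equals a constant $k\ge0$ on an open set $\mathcal U$, then $f$, extended by $k$ to $t\le t_0$, is a continuous weak solution in $\R\times\mathcal U$.
\item Let $F\ge0$ be continuous and in $W^{1,1}_\loc$ on $[t_0,t_1]\times\R^2$, and positive if $m<1$. Assume that $\pa_vF^m\in L^2_\loc$ and that $\pa_vF=0$ for $|v|\ge K(1+|x|)$, for some $K\ge1$. If $\Y F\ge\pa_v(a\pa_vF^m)$ and $F(t_0)\ge f_0$, then $F\ge f$. If both inequalities are reversed and $F$ has compact support, then $F\le f$.
\end{enumerate}
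\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:cauchy}}]
\leavevmode
\step{1}{Construction}

For $\eps\in(0,1)$ let $g_0=(f_0^m+\eps^m)^{1/m}-\eps\in C_c(\R^2)$. Consider the convex set of continuous functions $\bar g$ on $(t_0,\infty)\times\R^2$ with $0\le\bar g\le\max g_0$, endowed with locally uniform convergence. Map $\bar g$ to the solution of
\[
\Y g=\pa_v\big(ma(\eps+\bar g)^{m-1}\pa_vg\big),\qquad g(t_0)=g_0.
\]
By Proposition \ref{prop:lin}(b) and (d), this map sends the set into a compact subset of itself. It is continuous, by the energy estimate and uniqueness. The Schauder--Tychonoff theorem provides a fixed point $g$.

The function $f_\eps=\eps+g\ge\eps$ is a weak solution, bounded uniformly in $\eps$. Conservation of mass bounds $f_\eps-\eps$ in $L^\infty_tL^1_{x,v}$. Testing with $f_\eps^m-\eps^m$ bounds $\pa_vf_\eps^m$ in $L^2$. Both bounds are uniform in $\eps$.

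By Theorem \ref{thm:holder}, a subsequence converges locally uniformly to a continuous function $f$, with $f\in L^\infty_tL^1_{x,v}$ and $\pa_vf^m\in L^2$. It solves the equation, and it is a weak solution by Lemma \ref{lem:auto}. In the situation of (a), $f_\eps$ extended by the constant $(k^m+\eps^m)^{1/m}$ is a weak solution in $\R\times\mathcal U$. The same compactness argument then proves (a).

\step{2}{Comparison}

Let $F$ be a supersolution as in (b), and set $F_\eps=(F^m+\eps^m)^{1/m}$. Then $\pa_vF_\eps^m=\pa_vF^m$, and $\Y F_\eps=(F/F_\eps)^{m-1}\Y F$ tends to $\Y F$ in $L^1_\loc$. The difference $w=f_\eps-F_\eps$ satisfies $w(t_0)\le0$ and
\[
\Y w\le\pa_v\big(a\,\pa_v(f_\eps^m-F_\eps^m)\big)+|\Y F_\eps-\Y F|.
\]
Apply \eqref{eq:chain} with $\beta_\delta$ as in \eqref{eq:beta}. On $\{0<w<\delta\}$ we have $\pa_v(f_\eps^m-F_\eps^m)=mf_\eps^{m-1}\pa_vw+O(\delta)|\pa_vF_\eps|$. The term containing $\beta_\delta''$ is therefore at most $C_\eps\delta|\pa_vF_\eps|^2$.

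We let $\delta\to0$ and then $\eps\to0$. For $0\le\phi\in C_c^\infty(\R^2)$ and $t\in(t_0,t_1]$, this gives
\begin{equation}\label{eq:comp}
\int(f-F)_+(t)\,\phi\le\int_{t_0}^t\!\!\int\Big((f-F)_+\,v\,\pa_x\phi-a\,\pa_v(f^m-F^m)_+\,\pa_v\phi\Big).
\end{equation}
Take $\phi=\chi(x/R)\,\chi(v/(4KR))$, where $R\ge1$, $\chi=1$ on $[-1,1]$ and $\supp\chi\subset[-2,2]$. Then $|v\pa_x\phi|\le C\,\mathbf 1_{\{|x|\ge R\}}$ and $\|\pa_v\phi\|_{L^2(\R^2)}\le C$. Moreover $\pa_vF=0$ on the support of $\pa_v\phi$. The right-hand side of \eqref{eq:comp} is thus at most
\[
C\int_{t_0}^{t_1}\!\!\int_{\{|x|\ge R\}}f+C\,\|\pa_vf^m\|_{L^2(\{|v|\ge R\})},
\]
which tends to zero as $R\to\infty$. Hence $f\le F$.

For a compactly supported subsolution, exchange $f$ and $F$ in \eqref{eq:comp} and take $\phi=1$ near the support of $F$.
\end{proof}

\subsection{The case \texorpdfstring{$m>1$}{m>1}: proof of Theorem \ref{thm:wall}}

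Near $(t,x,v)=(1,1,10)$ we have $\xi>4$, so $a=1$ and $F>0$ there. Let $F_0$ be a solution from Proposition \ref{prop:ell}, centred at this point by a Galilean translation. We take $\Sigma(1)$ and $D(1)$ so small that $F_0(1)\le F(1)$ and that $F_0$ is supported in $\{x>0,\ \xi>4\}$ on a short interval $[1,t_1]$.

Let $f$ be given by Lemma \ref{lem:cauchy} with $t_0=1$ and $f_0=F_0(1)$. Then $f\le F$ for all $t>1$, so $f$ vanishes on $\{v\le0\}$. Also $f\ge F_0$ on $(1,t_1]$.

Let $\ell$ be the smallest velocity in the support of $f_0$. The velocity support of $F_0$ grows strictly, so $f$ is not identically zero in $\{v<\ell\}$. By Lemma \ref{lem:cauchy}(a), its extension by zero to $t\le1$ is a weak solution in this half-space. Since $v$ is bounded from below on $\{f>0\}$, Lemma \ref{lem:obs} shows that $\Har(m,\Lambda_1)$ fails. \qed

\subsection{The case \texorpdfstring{$m<1$}{m<1}: proof of Theorem \ref{thm:hole}}

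Choose $f_0\in C_c(\R^2)$ with $0\le f_0\le F(-1)$, equal to a positive constant near $(x,v)=(-1,1)$. Let $f$ be given by Lemma \ref{lem:cauchy} with $t_0=-1$. Then $f\le F$ for $-1<t<0$.

Consider the free transport line $z(t)=(t,t,1)$, on which $\xi=1$. By Lemma \ref{lem:cauchy}(a), $f(z(t))>0$ for $t$ close to $-1$. On the other hand,
\[
f(z(t))\le F(z(t))\le C|t|^{p}\qquad\text{for }-1<t<0,
\]
so $f(z(0))=0$ by continuity.

Let $t_*\in(-1,0]$ be the first zero of $f(z(t))$. Suppose that $\Har(m,\Lambda_1)$ holds, and take $0<\tau<(t_*+1)/(R+1)$. Put $z_0=z(t_*-\tau)$, $k=f(z_0)>0$ and $r^2=\tau k^{m-1}$. Then $z_0\circ\Dil_{k,r}\Cyl_R\subset\{t>-1\}$, and \eqref{eq:H} gives $f(z(t_*))>0$. This is a contradiction. \qed

\appendix

\section{Key linear estimates}

We consider the linear equation
\begin{equation}\label{eq:lin}
\Y g=\na\cdot(A\na g),
\end{equation}
where $A$ is measurable and symmetric, with eigenvalues between two positive constants. Subsolutions and supersolutions belong locally to $L^\infty_tL^2_{x,v}\cap L^2_{t,x}H^1_v$ and satisfy the corresponding inequality in distributions. By \eqref{eq:chain}, they are also subsolutions and supersolutions in the sense of \cite{GM}. Constants depend on $d$ and on the ellipticity constants.

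\begin{proposition}\label{prop:lin}
\leavevmode
\begin{enumerate}[\rm(a)]
\item \cite[Proposition 12]{GM} A nonnegative subsolution in $Q_1$ satisfies $\|g\|_{L^\infty(Q_{1/2})}\le C\|g\|_{L^2(Q_1)}$.
\item \cite{GIMV}, \cite[Theorem 7]{GM} There is $\alpha_0\in(0,1)$ such that a solution in $Q_1$ satisfies $\osc_{Q_\rho}g\le C\rho^{\alpha_0}\|g\|_{L^\infty(Q_1)}$ for $\rho\le1$.
\item \cite[Theorem 5]{GM} Let $\omega=1/40$ and $\varsigma=19/3200$. There is $q_0>0$ such that a nonnegative supersolution in $Q_1$ satisfies
\[
\Big(\int_{Q_\omega((-\varsigma,0,0))}g^{q_0}\Big)^{1/q_0}\le C\,\inf_{Q_\omega}g.
\]
\item \cite{AIN1,AIN2} For $g_0\in L^2$ and $\mathcal E\in L^2$, the problem $\Y g=\na\cdot(A\na g+\mathcal E)$, $g(t_0)=g_0$, has a unique solution in $L^2_{t,x}H^1_v$ on $(t_0,t_1)\times\R^{2d}$. It is continuous in time with values in $L^2$, and
\[
\sup_t\|g(t)\|_{L^2}+\|\na g\|_{L^2}\le C\big(\|g_0\|_{L^2}+\|\mathcal E\|_{L^2}\big).
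\]
If $\mathcal E=0$ and $0\le g_0\in C_c$, then $0\le g\le\max g_0$ and $\int g(t)=\int g_0$.
\end{enumerate}
\end{proposition}

The next lemma follows from (c) by a standard chain of cylinders.

\begin{lemma}\label{lem:chain}
Let $K^-,K^+\subset\{t\le0\}$ be products of a compact time interval and two closed balls, with every time in $K^-$ smaller than every time in $K^+$. There is $R>0$, and for each $\nu>0$ there is $\eta>0$, such that a nonnegative supersolution of \eqref{eq:lin} in $Q_R$ with $|\{g\ge1\}\cap K^-|\ge\nu$ satisfies $g\ge\eta$ a.e.\ in $K^+$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:chain}}]
Any $z^-\in K^-$ is joined to any $z^+\in K^+$ by a curve $(t,P(t),P'(t))$, where $P$ is a cubic polynomial with uniformly bounded coefficients. Choose $R$ so that $Q_1(z)\subset Q_R$ for all $z$ on these curves.

Fix a small $r_1$. By a covering argument, there is $z^-\in K^-$ such that $|\{g\ge1\}\cap Q_{\omega r_1/4}(z^-)|\ge c(r_1)\nu$. Given $z^+$, divide the curve by points $z_0=z^-,\dots,z_n=z^+$ with time step $\varsigma r^2$, for some $r\in[r_1/2,r_1]$.

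The point $z_{j+1}\circ(-\varsigma r^2,0,0)$ has the same time as $z_j$. It differs from $z_j$ by $O(r^2)$ in $v$ and by $O(r^4)$ in $x$. For small $r_1$, we thus have
\[
Q_{\omega r/2}(z_j)\subset Q_{\omega r}\big(z_{j+1}\circ(-\varsigma r^2,0,0)\big).
\]
Applying Proposition \ref{prop:lin}(c) in $Q_r(z_1),\dots,Q_r(z_n)$, with $n\le Cr_1^{-2}$, we get $g\ge\eta$ a.e.\ in $Q_{\omega r}(z^+)$.
\end{proof}

The last estimate uses Kolmogorov's kernel in the manner of \cite{PP} and \cite[Lemma 10]{GM}.

\begin{lemma}\label{lem:kolm}
Let $1<q<\frac{4d+2}{4d+1}$. Let $w$ be a bounded nonnegative function, $G$ an integrable vector field and $\mathfrak m$ a finite measure on $\{t<0\}$, all supported in $\overline{Q_1}$. If $(\Y-\Delta)w\le\na\cdot G+\mathfrak m$ in $\{t<0\}$, then
\[
\|w\|_{L^q}\le C\big(\|G\|_{L^1}+\|\mathfrak m\|\big).
\]
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:kolm}}]
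Kolmogorov's kernel has the form $\Gamma(t,x,v)=t^{-2d}\Gamma_1(t^{-3/2}x,t^{-1/2}v)$, where $\Gamma_1$ is a Gaussian. For $0\le\varphi\in C_c^\infty(\{t<0\})$, let
\[
\psi(t',x',v')=\int_{\{t>t'\}}\Gamma\big(t-t',\,x-x'-(t-t')v',\,v-v'\big)\,\varphi(z)\dd z.
\]
This function is smooth and nonnegative, vanishes near $t'=0$, and solves $-\Y\psi-\Delta\psi=\varphi$.

For $t\le1$, the $L^q_{x,v}$ norms of $\Gamma$, $\na_v\Gamma$ and $t\na_x\Gamma$ are at most $Ct^{-\frac12-2d(1-\frac1q)}$. The $q$-th power of this bound is integrable on $(0,1)$, by the choice of $q$. Hence $|\psi|+|\na\psi|\le C\|\varphi\|_{L^{q'}}$ for $t'\ge-1$. Testing the inequality with $\psi$ gives
\[
\int w\varphi\le C\big(\|G\|_{L^1}+\|\mathfrak m\|\big)\|\varphi\|_{L^{q'}},
\]
and the result follows by duality.
\end{proof}

\end{document}
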